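# Logarithmic slowdown of solitary waves on hyperbolic space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the long-time motion of ground states of the focusing cubic Schrödinger equation on $\mathbb H^3$, with no symmetry assumption. For all large frequencies outside a discrete set, a localized solution that stays near the ground states splits into a ground state and a free wave. Unlike in $\mathbb R^3$, the solitary wave does not keep its velocity. At frequency $\omega$ and speed $\nu$ it radiates at the rate $e^{-\pi\omega/\nu}$, up to powers of $\nu$. As a result, either its center converges, or it escapes to infinity with speed asymptotic to $\pi\omega_+/\log t$, where $\omega_+$ is the final frequency. Any small kick with nonzero momentum produces the second behavior, once the single unstable mode is adjusted.

## 1. Introduction

This paper describes how a solitary wave of
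$$i\partial_tu=Lu-|u|^2u,\qquad L=-\Delta_{\mathbb H^3}-1, \tag{1.1}$$
moves for large times. The shift in $L$ changes $u$ only by a phase and places the spectrum at $[0,\infty)$. For each $\omega>0$ there is a standing wave $e^{i\omega t}Q_\omega$, where $Q_\omega$ is the positive radial solution of $(L+\omega)Q=Q^3$.

Lawrie, Lührmann, Oh and Shahshahani [LLOS1] developed local smoothing estimates on hyperbolic space in order to study the stability of solitary waves. Their estimates concern operators localized near a fixed origin. A ground state of (1.1), however, is free to move, and there is no Galilean symmetry to bring it to rest. We show that its motion is governed by a friction force that is smaller than every power of the speed.

To compute this force we prove a tunnelling estimate in angular momentum. A wave of speed $\nu$ can radiate only through spherical harmonics of degree about $\omega/\nu$ or higher. We follow the nonlinear profile up to that degree, losing only powers of $\nu$.

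### 1.1. Statements of the main results

Fix an origin $o$, let $r=d(\cdot,o)$, and set $\|f\|_\Sigma=\|f\|_{H^1}+\|\langle r\rangle^2f\|_{L^2}$. For an isometry $g$ write $g_*f=f\circ g^{-1}$.

**Definition 1.1.** A solution $u\in C([0,\infty);H^1)$ of (1.1) is *$\delta$-trapped at $\omega_0$* if
$$\sup_{t\ge0}\ \inf_{\gamma,g}\ \|u(t)-e^{i\gamma}g_*Q_{\omega_0}\|_{H^1}\le\delta .$$

**Theorem 1.2.** There are $\omega_*>0$ and a closed discrete set $\mathcal E\subset(0,\infty)$ such that for each $\omega_0\in[\omega_*,\infty)\setminus\mathcal E$ there is $\delta>0$ with the following property. Let $u$ be $\delta$-trapped at $\omega_0$, with $u(0)\in\Sigma$. Then there are $\omega_+>0$, $u_+\in H^1$ and $C^1$ curves $\gamma(t)\in\mathbb R$, $x(t)\in\mathbb H^3$ such that
$$\big\|u(t)-e^{i\gamma(t)}Q_{\omega_+}(d(\cdot,x(t)))-e^{-itL}u_+\big\|_{L^2}\to0\qquad(t\to\infty),$$
and one of the following holds.

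1. *(Rest)* $|\dot x(t)|=O(t^{-2})$, so $x(t)$ converges in $\mathbb H^3$.
2. *(Drift)*
$$|\dot x(t)|=\frac{\pi\omega_+}{\log t+O(\log\log t)},\qquad d(x(t),o)=(\pi\omega_++o(1))\frac{t}{\log t}.$$

The linearized flow at $Q_{\omega_0}$ has one growing mode $\psi_+$ (Proposition 2.2). The next theorem shows that a kick leads to drift. Here $P_v$ is the momentum operator of Section 2.1.

**Theorem 1.3.** Let $\omega_0$ be as above. Let $f\in\Sigma$ satisfy $\operatorname{Re}\int f\,\overline{P_vQ_{\omega_0}}\ne0$ for some $v$. For all small $\varepsilon>0$ there is a real $h=O(\varepsilon)$ such that the solution with data $Q_{\omega_0}+\varepsilon f+h\psi_+$ is $O(\varepsilon)$-trapped and drifts.

**Remark 1.4** (Universality). The drift law depends on the data only through $\omega_+$, the gap between the final frequency and the continuous spectrum. The initial speed is forgotten.

**Remark 1.5** (On the hypotheses). By scaling, large $\omega$ means weak curvature. Largeness is used for the spatial decay of $Q_\omega$, and to transfer known spectral properties from $\mathbb R^3$. The published proofs of those properties are computer-assisted; see (E) in Section 2.4. The set $\mathcal E$ is the zero set of the analytic function (5.3). We do not know whether it is empty.

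### 1.2. History and related works

*1.2.1. Euclidean space.* For the cubic equation on $\mathbb R^3$, Schlag [Sc] constructed a codimension-one manifold of solutions that scatter to solitons, and Beceanu [Be] extended this to the critical space. There the velocity has a limit, which is in general nonzero. Our use of Wiener's lemma for a moving potential is Beceanu's idea.

Deriving a dissipative law for the parameters from the outgoing field goes back to Buslaev–Perelman [BuP] and Soffer–Weinstein [SW]. Fröhlich–Gang [FG] obtained friction by Cherenkov radiation in a particle–field model. In those works the damping is polynomial. Logarithmic decay caused by radiation beyond all orders was predicted by Segur–Kruskal [SK] for small $\phi^4$ oscillations. See [GGSZ] for a rigorous analysis of the associated Stokes constant.

*1.2.2. Hyperbolic space.* The free dispersive estimates are due to Banica [Ba] and Anker–Pierfelice [AP]. Ground states were studied by Mancini–Sandeep [MS], Christianson–Marzuola [CM] and Ganguly–Sandeep [GS]. Banica–Duyckaerts [BD] treated radial dynamics below the ground state. The estimates of [LLOS1] were applied in [LLOS2] to the asymptotic stability of harmonic maps, which are held in place by their boundary values. We know of no earlier result on the asymptotic stability of a moving solitary wave on hyperbolic space, nor of an earlier statement of the drift law.

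### 1.3. Structure of the paper

Sections 2 and 3 contain preliminaries and an overview of the argument. Section 4 constructs approximate travelling waves, and Section 5 computes their radiation. Section 6 proves local decay around a moving wave. Section 7 proves the theorems.

## 2. Preliminaries, function spaces and the linearized operator

### 2.1. Notation

We write $(f,h)=\operatorname{Re}\int f\bar h$ and $\|f\|_{H^s}=\|(L+1)^{s/2}f\|_2$. Implicit constants may depend on $\omega_0$. For $v\in T_o\mathbb H^3=\mathbb R^3$, let $X_v$ be the Killing field with $X_v(o)=v$ and $\nabla X_v(o)=0$, and put $P_v=-iX_v$. The subscript $j$ refers to a basis vector. The reflection of $f$ through $o$ is $\check f$.

### 2.2. The momentum operator in polar coordinates

Fix a unit vector $e$, let $\theta$ be the angle from $e$, and put $P=P_e$. Then $X_e=\cos\theta\,\partial_r-\coth r\sin\theta\,\partial_\theta$. Expand axisymmetric functions in normalized zonal harmonics:
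$$f=\sum_{\ell\ge0} i^\ell f_\ell(r)\,\frac{\Theta_\ell(\theta)}{\sinh r}.$$
Sobolev norms of $f_\ell$ mean those of the corresponding term. On $f_\ell\in L^2(dr)$ the operator $L$ acts as $L_\ell=-\partial_r^2+\ell(\ell+1)\sinh^{-2}r$. Hence, using Hardy's inequality when $\ell=0$,
$$\|f_\ell/\sinh r\|_2\lesssim\langle\ell\rangle^{-1}\|f_\ell\|_{H^1},\qquad \|f_\ell\|_{H^{-1}}\lesssim\langle\ell\rangle^{-1}\|\sinh r\,f_\ell\|_2. \tag{2.1}$$

Put $A_\ell=-\partial_r+\ell\coth r$ and $c_\ell=\ell/\sqrt{4\ell^2-1}$. Direct computation gives $A_\ell^*A_\ell=L_{\ell-1}+\ell^2$, $A_\ell A_\ell^*=L_\ell+\ell^2$ and
$$(Pf)_\ell=c_\ell A_\ell f_{\ell-1}+c_{\ell+1}A_{\ell+1}^*f_{\ell+1}.$$
The normalized eigenfunctions of $L_\ell$ are therefore $\phi_0=\sqrt{2/\pi}\sin kr$ and $\phi_\ell=(\ell^2+k^2)^{-1/2}A_\ell\phi_{\ell-1}$. Under the unitary map $\hat f_\ell(k)=\int f_\ell\phi_\ell\,dr$, the operator $L$ becomes $k^2$. The operator $P$ becomes the Jacobi matrix with zero diagonal and off-diagonal entries
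$$a_\ell(k)=c_\ell\sqrt{\ell^2+k^2}.$$

Its orthonormal polynomials $p_\ell(\xi,k)$ satisfy $p_0=1$ and $\xi p_\ell=a_\ell p_{\ell-1}+a_{\ell+1}p_{\ell+1}$, with $p_{-1}=0$. By the mean value property, the Fourier transform of their measure is the spherical function $\sin(ks)/(k\sinh s)$. The measure therefore has density
$$\mathsf m(\xi,k)=\frac{\sinh\pi k}{2k(\cosh\pi k+\cosh\pi\xi)}. \tag{2.2}$$

We also need a stationary local smoothing estimate. For $\ell\ge1$ and $V=\ell(\ell+1)\sinh^{-2}r$, integrating $(\phi_\ell'^2+(k^2-V)\phi_\ell^2)'=-V'\phi_\ell^2$ gives $\int|V'|\phi_\ell^2=2k^2/\pi$. So for all $\ell\geq 0$, the case $\ell=0$ being trivial,
$$\|\phi_\ell(k,\cdot)/\sinh r\|_2\lesssim k\langle\ell\rangle^{-1}. \tag{2.3}$$

### 2.3. Function spaces and free decay

Let $\|f\|_Y=\|f\|_4+\|\langle r\rangle^{-2}f\|_2$, with dual $Y^*=L^{4/3}+\langle r\rangle^{-2}L^2$. Let $\|f\|_{\mathcal D^s}$ be the sum of $\|\langle r\rangle^2\mathcal Zf\|_{H^s}$ over all products $\mathcal Z$ of at most two elements of a basis of Killing fields. Put $\mathfrak d(t)=\min(|t|^{-3/4},|t|^{-3/2})$.

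**Lemma 2.1.** Uniformly over isometries $g$,
$$\|g_*e^{-itL}f\|_Y\lesssim\mathfrak d(t)\|f\|_{Y^*},\qquad \|g_*e^{-itL}f\|_Y\lesssim\langle t\rangle^{-3/2}\|f\|_\Sigma .$$

*Proof.* The kernel of $e^{-itL}$ is $(4\pi it)^{-3/2}e^{id^2/4t}\varphi(d)$, where $\varphi(d)=d/\sinh d$ is a positive definite spherical function. Set $[f]^2=\iint\varphi(d(x,y))|f(x)||f(y)|$, which is invariant under isometries. By Cauchy–Schwarz,
$$|(g_*e^{-itL}f,h)|\lesssim|t|^{-3/2}[f][h],\qquad\|e^{-itL}f\|_\infty\lesssim|t|^{-3/2}[f].$$
The Kunze–Stein inequality gives $[f]\lesssim\|f\|_{4/3}$ (see [AP]). The mean value property gives $\varphi*(\langle r\rangle^{-4}\varphi)=C\varphi$, so Schur's test gives $[f]\lesssim\|\langle r\rangle^2f\|_2$. This settles $|t|\ge1$.

For $|t|\le1$, interpolation with the $L^2$ bound gives the factor $|t|^{-3/4}$ for $L^{4/3}\to L^4$ and for $\langle r\rangle^{-2}L^2\to L^4$. Duality and Sobolev embedding give the remaining cases. ∎

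### 2.4. Ground states and the linearized operator

By [MS], for each $\omega>0$ the positive radial solution $Q=Q_\omega\in H^1$ is unique and decreasing. It minimizes $((L+\omega)f,f)/\|f\|_4^2$ and is $O(e^{-(1+\sqrt\omega)r})$. Let
$$L_+=L+\omega-3Q^2,\quad L_-=L+\omega-Q^2,\quad \mathcal V\eta=Q^2(2\eta+\bar\eta),\quad\mathcal L=L+\omega-\mathcal V.$$
Then $L_-\ge0$ with kernel spanned by $Q$, and $L_+$ has exactly one negative eigenvalue. By [GS], $\ker L_+=\{X_vQ\}$. In particular $Q_\omega$ is analytic in $\omega$.

With $\sigma_3=\operatorname{diag}(1,-1)$ and $\mathsf A=\left(\begin{smallmatrix}2&1\\1&2\end{smallmatrix}\right)$, put $\mathcal H=\sigma_3(L+\omega-Q^2\mathsf A)$. Its Birman–Schwinger operator on $L^2\times L^2$ is
$$\mathcal B(\lambda)=I-i\int_0^\infty e^{i\lambda\tau}\,Q\,e^{-i\tau\sigma_3(L+\omega)}\sigma_3\,Q\mathsf A\,d\tau .$$
We use the following known facts about the Euclidean analogue, with $L=-\Delta_{\mathbb R^3}$ and $\omega=1$.

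**(E)** The only real eigenvalue of $\mathcal H$ is $0$, with algebraic multiplicity eight. The thresholds $\pm1$ are not resonances. There is a pair of simple imaginary eigenvalues.

See [Sc] for the root space and the imaginary pair. See Marzuola–Simpson [MaS] for the remaining assertions, and also [CHS, LY]. Non-invertibility of $\mathcal B$ in the interior of the essential spectrum produces an eigenvalue [ES]. So (E) implies that the Euclidean $\mathcal B(\lambda)$ is invertible for all real $\lambda\ne0$.

**Proposition 2.2.** For all large $\omega$ the following hold on $\mathbb H^3$.

- (a) $\mathcal B(\lambda)$ is invertible for real $\lambda\neq0$.
- (b) $(\partial_\omega Q,Q)\ne0$.
- (c) There are $e_0>0$ and smooth radial nonzero $\psi_\pm\in\Sigma$ with $\psi_-=\overline{\psi_+}$ and $-i\mathcal L\psi_\pm=\pm e_0\psi_\pm$.

*Proof.* Write $Q\sinh r=z(\sqrt\omega r)$. Then $-z''+z=z^3/(\omega\sinh^2(y/\sqrt\omega))$, and the coefficient differs from $y^{-2}$ by at most $1/(3\omega)$. By the implicit function theorem and uniqueness, $q(y)=z(|y|)/|y|$ converges in $H^2(\mathbb R^3)$ to the Euclidean ground state.

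In normal coordinates dilated by $\sqrt\omega$, the operator $\omega^{-1}Qe^{-i\tau L/\omega}Q$ is unitarily equivalent to the one with kernel
$$q(y)(4\pi i\tau)^{-3/2}e^{i\omega d^2/4\tau}\varphi(d)\,q(y').$$
For each $\tau>0$ this converges in Hilbert–Schmidt norm to its Euclidean counterpart. Its operator norm is $O(\langle\tau\rangle^{-3/2})$. Hence $\mathcal B(\omega\lambda)$ converges uniformly for $\operatorname{Im}\lambda\ge0$. Using the resolvent kernel $e^{-\kappa d}/(4\pi\sinh d)$, its holomorphic extension also converges near $\lambda=0$.

By the operator Rouché theorem [GoS], the total multiplicity near $0$ is eight. The root space at $0$ already contains the eight vectors $iQ$, $X_jQ$, $\partial_\omega Q$, $L_-^{-1}P_jQ$. This proves (a). It also proves (b), since otherwise $iL_-^{-1}\partial_\omega Q$ would be a ninth.

The simple imaginary eigenvalues persist, and they stay imaginary by the symmetry $\lambda\mapsto-\bar\lambda$. The eigenfunctions are radial by simplicity and decay exponentially. This proves (c). ∎

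## 3. Overview of the scheme

A wave travelling with velocity $v$ would solve $(L+\omega-P_v)\Phi=|\Phi|^2\Phi$. By Section 2.2, the operator on the left is positive on harmonics of degree somewhat below
$$\xi=\omega/|v|,$$
and loses positivity near that degree. We solve the equation up to this turning point. The error is measured by
$$\varrho=\xi^{C_0}e^{-\pi\xi/2}\qquad(\varrho=0\text{ if }v=0),$$
where $C_0$ is an absolute integer. Set $K=2C_0+6$. We call $i\Phi$, $X_j\Phi$, $\partial_\omega\Phi$, $\partial_{v_j}\Phi$ the *tangent vectors* and denote any of them by $T$.

**Proposition 3.1.** There is an analytic function $S\not\equiv0$ on $(0,\infty)$ with the following property. Let $\omega_0>4K^2$. For $(\omega,v)$ near $(\omega_0,0)$ there is an $O(3)$-covariant family $\Phi=\Phi_{\omega,v}$ such that, with
$$\mathcal R=(L+\omega-P_v)\Phi-|\Phi|^2\Phi,\qquad Z=-i\int_0^\infty e^{-i\tau(L+\omega-P_v)}\mathcal R\,d\tau\in Y,$$
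the following hold for all $s$ and $n$.

- (a) $\Phi$ is $C^2$ with values in $\mathcal D^s$. At $v=0$ we have $\Phi=Q_\omega$ and $\partial_{v_j}\Phi=L_-^{-1}P_jQ_\omega$. On $\{r\ge\frac12\log\xi\}$ the tangent vectors are $O(|v|^K)$ in $L^4\cap Y^*$.
- (b) $\|\mathcal R\|_{\mathcal D^s}+\|\partial_{\omega,v}\mathcal R\|_{\mathcal D^s}\lesssim_s\varrho$ and $|(\mathcal R,T)|\lesssim\varrho^2$.
- (c) $\|Z\|_{L^4(r\le\frac12\log\xi+1)}\lesssim_n|v|^n\varrho$.
- (d) Let $\Gamma=-(i\mathcal R,Z)$ and $\Gamma'=-(iP_v\mathcal R,Z)$. If $S(\omega_0)\neq0$, then $\Gamma'\ge\omega\Gamma\gtrsim\xi^{-5}e^{-\pi\xi}$.

Here $Z$ is the outgoing field, and $\Gamma$ and $\Gamma'/|v|$ are its fluxes of mass and momentum. The upper bound (b) and the lower bound (d) have the same exponent. The remaining powers of $\xi$ are absorbed by (a) and (c), which say that $Z$ barely overlaps the soliton.

We take $\mathcal E=\{S=0\}$, and $\omega_*>4K^2$ so large that Proposition 2.2 applies. In Section 7 we show that $\dot\xi=\xi^{O(1)}e^{-\pi\xi}$ whenever the current radiation dominates what remains from other times. Integrating gives $\pi\xi\sim\log t$.

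## 4. Approximate travelling waves

In this section $v=\nu e$ and functions are axisymmetric. We allow complex $\omega$ near any fixed $\omega_0>0$ and small complex $\nu\ne0$, and set $\xi=|\omega/\nu|$. For $1\le M\le\xi-5$, let $\Pi=\Pi_M$ project onto degrees at most $M$. We solve
$$(L+\omega-\nu\Pi P)\Phi=\Pi(\Phi^2\check\Phi),\qquad\Phi=\Pi\Phi. \tag{4.1}$$
For real parameters the coefficients $\Phi_\ell$ will be real, so that $\check\Phi=\bar\Phi$.

The linearization at $\nu=0$ is $Df=(L+\omega)f-Q^2(2f+\check f)$. It equals $L_+$ on even degrees and $L_-$ on odd degrees. By Section 2.4 it is invertible.

### 4.1. Weighted estimates

For $0\le\sigma\le1$ define
$$\lambda_j^\sigma=\exp\operatorname{arccosh}\max\Big(1,\frac{\sigma\xi}{j+1/4}\Big),\qquad W_\ell^\sigma=\prod_{j=1}^\ell\lambda_j^\sigma .$$
We omit the superscript when $\sigma=1$. Since $\int_0^1\operatorname{arccosh}(1/y)\,dy=\pi/2$,
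$$W_\ell\gtrsim\xi^{-2}e^{\pi\xi/2}\qquad(\ell\ge\xi-20). \tag{4.2}$$
With $m=1+\xi^{-4}r^2$, put
$$\|f\|_{(\sigma)}=\sum_\ell\langle\ell\rangle^{-1}W_\ell^\sigma\|mf_\ell\|_{H^1},\qquad \|F\|_{(\sigma)}'=\sum_\ell W_\ell^\sigma\|mF_\ell\|_{H^{-1}}.$$

**Lemma 4.1.** The operator $D-\nu\Pi P$ is invertible on the range of $\Pi$. Uniformly in $\sigma,M,\nu$,
$$\|f\|_{(\sigma)}\lesssim\|(D-\nu\Pi P)f\|'_{(\sigma)} .$$

*Proof.* First replace $m$ by $1$. Let $F=(D-\nu\Pi P)f$ and $x_\ell=\|f_\ell\|_{H^1}$. For $\ell\ge\ell_0$, a large constant,
$$\sup_k\frac{a_\ell(k)}{|\omega+k^2|}=\frac{a_\ell(0)}{|\omega|}=\frac{\ell}{2|\omega|}(1+O(\ell^{-2})).$$
By (2.1), $Q^2$ has norm $O(\ell^{-2})$ from $H^1$ to $H^{-1}$ in degree $\ell$. Thus
$$x_\ell\le\frac{1+C\ell^{-2}}{2\xi}\big(\ell x_{\ell-1}+(\ell+1)x_{\ell+1}\big)+C\|F_\ell\|_{H^{-1}}. \tag{4.3}$$

We claim that $(\ell+\frac54)\lambda^\sigma_{\ell+1}+(\ell+\frac14)/\lambda^\sigma_\ell\le2\xi$ for $\ell\le M$. This is clear if $\lambda^\sigma_{\ell+1}=1$. Otherwise use that $(j+\frac14)\lambda_j^\sigma$ decreases while $j+\frac14\le\sigma\xi$. This bounds the left side by $(\ell+\frac14)(\lambda^\sigma_\ell+1/\lambda^\sigma_\ell)=2\sigma\xi$.

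Multiply (4.3) by $W^\sigma_\ell$ and sum. By the claim, the coefficient of $W^\sigma_\ell x_\ell$ on the right is at most $1-1/(5\ell)$. Hence
$$\sum_{\ell\ge\ell_0}\ell^{-1}W^\sigma_\ell x_\ell\lesssim W^\sigma_{\ell_0-1}x_{\ell_0-1}+\|F\|'_{(\sigma)}.$$
For $\ell<\ell_0$, the invertibility of $D$ and $1\le\lambda_j^\sigma\le2\xi$ give
$$W^\sigma_\ell x_\ell\lesssim W^\sigma_{\ell-1}x_{\ell-1}+\xi^{-1}W^\sigma_{\ell+1}x_{\ell+1}+\|F\|'_{(\sigma)},$$
with $x_{-1}=0$. This system is triangular up to $O(\xi^{-1})$, and the estimate follows.

Conjugation by $m$ changes the operator by $O(\xi^{-1})$ between these norms, because $|\nabla m|+|\Delta m|\lesssim\xi^{-2}m$. The same bounds hold with $t\nu$ in the operator for $0\le t\le1$. The method of continuity gives invertibility. ∎

**Lemma 4.2.** There is an absolute $\vartheta<1$ such that, if $\sigma'\ge\max(\vartheta\sigma,\xi^{-1/2})$ and $f^1,f^2,f^3$ have degree at most $M$,
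$$\sum_\ell W_\ell^\sigma\|m\sinh r\,(f^1f^2f^3)_\ell\|_2\lesssim\sum_{\rm cyclic}\|f^1\|_{(\sigma)}\|f^2\|_{(\sigma')}\|f^3\|_{(\sigma')}.$$
If $\sigma=\sigma'=1$, the factor $(5/2)^{(\ell-M)_+}$ may be inserted on the left.

*Proof.* If $n+\frac14\le\sigma'\xi$, then $\lambda_j^{\sigma'}\ge\lambda_n^{\sigma'}(n+\frac14)/(j+\frac14)$ for $j\le n$. Stirling's formula gives $W_n^{\sigma'}\gtrsim(2.6\lambda_n^{\sigma'})^n$. Choose $\vartheta$ so close to $1$ that $\lambda_j^\sigma\le1.1\lambda_j^{\sigma'}$. For larger $n$ we then have $W_n^{\sigma'}\gtrsim2.6^{\sigma'\xi}$ and $(\lambda_n^\sigma)^n\le1.1^{\sigma\xi}$. Consequently, for $n\le M$,
$$W_n^{\sigma'}\gtrsim\langle n\rangle^3(\lambda_n^\sigma)^n,\qquad W_n\gtrsim\langle n\rangle^3(\tfrac52\lambda_n)^n. \tag{4.4}$$

Consider single harmonics of degrees $\ell_1\ge\ell_2,\ell_3$. Their product contains only degrees with $|\ell-\ell_1|\le\ell_2+\ell_3$. For these,
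$$W^\sigma_\ell\le W^\sigma_{\ell_1}(\lambda^\sigma_{\ell_2})^{\ell_2}(\lambda^\sigma_{\ell_3})^{\ell_3},\qquad(\ell-M)_+\le\ell_2+\ell_3. \tag{4.5}$$
Since $|\Theta_\ell|\lesssim\langle\ell\rangle^{1/2}$, we have $|f^j|\lesssim\langle\ell_j\rangle^{1/2}\|f^j\|_{H^1}/\sinh r$. With (2.1),
$$\|m\sinh r\,f^1f^2f^3\|_2\lesssim\langle\ell_1\rangle^{-1}\langle\ell_2\rangle^{1/2}\langle\ell_3\rangle^{1/2}\prod_j\|mf^j\|_{H^1}.$$
Sum this using (4.4) and (4.5). ∎

### 4.2. The truncated problem

**Lemma 4.3.** Equation (4.1) has a solution $\Phi^M$ near $Q_\omega$, holomorphic in $(\omega,\nu)$. With $F^M=(\Phi^M)^2\check\Phi^M$,
$$\sum_\ell\langle\ell\rangle^{-1}W_\ell\big(\|m\Phi_\ell^M\|_{H^s}+\|mF_\ell^M\|_{H^s}\big)\lesssim_s1, \tag{4.6}$$
$$\|m(\Phi^{M+1}-\Phi^M)\|_{H^s}\lesssim_s\xi^2/W_M\qquad(M+1\le\xi-5). \tag{4.7}$$

*Proof. Step 1: Existence.* For $f=\Phi-Q$ the equation is $(D-\nu\Pi P)f=\nu PQ+\Pi N(f)$, where $N$ consists of quadratic and cubic terms. Fix a small $\sigma_0>0$. For large $\xi$ we have $\|\nu PQ\|'_{(\sigma_0)}\lesssim\sigma_0$. By Lemmas 4.1 and 4.2, Picard iteration converges in a ball $\|f\|_{(\sigma_0)}\lesssim\sigma_0$. The iterates are holomorphic, and their coefficients are real for real parameters.

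*Step 2: Raising $\sigma$ to one.* Suppose $\|\Phi\|_{(\sigma')}\lesssim1$, with $\sigma'\ge\sigma_0$, and let $\sigma=\min(1,\sigma'/\vartheta)$. Apply Lemma 4.1 to
$$(D-\nu\Pi P)\Phi=\Pi F^M-Q^2(2\Phi+\check\Phi).$$
By (2.1) and Lemma 4.2, the degrees above $n$ contribute $O(n^{-1})(1+\|\Phi\|_{(\sigma)})$. The other degrees contribute $O_n(1)$, since there $W^\sigma_\ell\le1.1^nW^{\sigma'}_\ell$. Taking $n$ large gives $\|\Phi\|_{(\sigma)}\lesssim1$. A fixed number of such steps reaches $\sigma=1$.

*Step 3: Regularity.* By (4.1),
$$\|m\Phi_\ell\|_{H^{s+1}}\lesssim\|mF^M_\ell\|_{H^{s-1}}+|\nu|\langle\ell\rangle\sum_\pm\|m\Phi_{\ell\pm1}\|_{H^s}.$$
We have $|\nu|\ell\lambda_\ell\lesssim1$, and $H^s\cdot H^s\cdot H^s\subset H^{s-1}$ for integers $s\ge1$. Summing with (4.4) and (4.5) proves (4.6) by induction on $s$.

*Step 4: Differences.* The difference $y=\Phi^{M+1}-\Phi^M$ solves
$$(D-\nu\Pi_{M+1}P)y=\Pi_{M+1}\big(N(f^{M+1})-N(f^M)\big)+G,$$
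where $f^M=\Phi^M-Q$ and $G$ is the degree $M+1$ part of $\nu P\Phi^M+F^M$. By (4.6), $\|mG\|_{H^s}\lesssim\xi/W_M$. By (2.1), Cauchy–Schwarz and (4.4),
$$\|f^1f^2y\|'_{(0)}\lesssim\|m\sinh r\,f^1f^2y\|_2\lesssim\|f^1\|_{(\sigma_0)}\|f^2\|_{(\sigma_0)}\|y\|_{(0)}$$
for any $f^1,f^2$ of degree at most $M+1$. So the nonlinear term is absorbed in Lemma 4.1 with $\sigma=0$. This gives (4.7) for $s=1$, and elliptic regularity gives the rest. ∎

### 4.3. Proof of Proposition 3.1(a) and (b)

Choose a smooth $\chi\ge0$ supported in $[10,12]$ whose integer translates sum to one. For real parameters set
$$\Phi=\sum_M\chi(\xi-M)\Phi^M,$$
and define $\Phi_{\omega,v}$ by rotating $e$ to $v/|v|$. Note that $\|\Phi\|_{(1)}\lesssim1$.

Each of the following operations costs an absolute power of $\xi$.

- Replacing $m$ by $\langle r\rangle^2$.
- Applying a Killing field, or differentiating in the direction of $v$. All degrees are $O(\xi)$, and $\sum X_j^2=\Delta+\Delta_{\mathbb S^2}$.
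- Differentiating in $\omega$ or $\nu$. Use Cauchy's estimate on discs of radius $c\xi^{-2}$, on which $\xi$ changes by at most one.

For fixed $n$ we have $W_n\simeq\xi^n$. Summing (4.7), $\Phi-\Phi^n$ and its first two parameter derivatives are $O(\xi^{C-n})$ in $\mathcal D^s$. By the implicit function theorem on functions of degree at most $n$, $\Phi^n_{\omega,v}$ is analytic near $(\omega_0,0)$ with values in $e^{-a\langle r\rangle}H^s$, for any $0<a<\sqrt{\omega_0}$. Taking $a>2K$ and $n$ large proves (a).

The residual of $\Phi^M$ is $\mathcal R^M=-(1-\Pi_M)(\nu P\Phi^M+F^M)$. The difference $\mathcal R-\sum_M\chi(\xi-M)\mathcal R^M$ is at least quadratic in $\Phi^{M+1}-\Phi^M$. So (4.2), (4.6) and (4.7) give the first bound in (b), once $C_0$ is large.

They also show that the part of $\mathcal R$ of degree at most $\xi-15$ is $O(\varrho^2)$, and that the part of $T$ of higher degree is $O(\varrho)$. This gives the second bound. ∎

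## 5. The radiation rate

Here $v=\nu e$ with $\nu>0$, and $H=L+\omega-\nu P$. Put $Z_\mu=-(H-i\mu)^{-1}\mathcal R$ for $\mu>0$. By Lemma 2.1, $\|Z_\mu-Z\|_Y\lesssim\mu^{1/2}\varrho$.

### 5.1. Proof of Proposition 3.1(c)

Take $\mu=\xi^{-2n}$. Since $H$ commutes with $L$, we have $\|Z_\mu\|_{H^s}\lesssim_s\mu^{-1}\varrho$. For $\ell\le\xi/4$, the equation for $Z_\mu$ shows that $x_\ell=\|(Z_\mu)_\ell\|_{H^1}$ obeys
$$x_\ell\le\tfrac15(x_{\ell-1}+x_{\ell+1})+C\varrho^2 .$$
Iterating, the part of degree at most $\xi/8$ is $O(e^{-c\xi}\varrho)$ in $H^1$.

On $\{r\le\frac12\log\xi+2\}$ the rotation fields and their derivatives are $O(\xi^{1/2})$. Apply $\Delta_{\mathbb S^2}^j$ to the part of degree above $\xi/8$. Its $H^1$ norm on this ball is then $O(\xi^{-j}\mu^{-1}\varrho)$. Take $j=3n$ and use Sobolev embedding. ∎

### 5.2. Proof of Proposition 3.1(d)

*Step 1: The flux formula.* Write $f^\sharp(\xi',k)=\sum_\ell\hat f_\ell(k)p_\ell(\xi',k)$ and $h=k^2+\omega-\nu\xi'$. By the spectral theorem,
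$$\Gamma=\lim_{\mu\downarrow0}\iint\frac{\mu}{h^2+\mu^2}|\mathcal R^\sharp|^2\,\mathsf m\,d\xi'\,dk.$$
The formula for $\Gamma'$ has the extra factor $\nu\xi'=\omega+k^2-h$. The term with $h$ tends to zero by dominated convergence. Hence $\Gamma'\ge\omega\Gamma$.

Let $\xi_k=\xi+k^2/\nu$ and $F=|\Phi|^2\Phi$. Since $\Phi$ has finitely many harmonics, $(H\Phi)^\sharp=h\Phi^\sharp$, which vanishes at $\xi'=\xi_k$. Fatou's lemma and (2.2) give
$$\Gamma\gtrsim\xi e^{-\pi\xi}\int_0^{\xi^{-2}}|F^\sharp(\xi_k,k)|^2\,dk.$$
It remains to prove that, uniformly for $0<k\le\xi^{-2}$ and $\omega$ near $\omega_0$,
$$k^{-1}F^\sharp(\xi_k,k)\to\sqrt{4\pi}\,S(\omega)\qquad(\nu\to0). \tag{5.1}$$

*Step 2: Bounds for the polynomials.* Let $M=\lfloor\xi-10\rfloor$, $p_\ell=p_\ell(\xi_k,k)$ and $a_j=a_j(k)$. The $a_j$ increase, and $j\le2a_j\le j+1$. For $j\le M+1$ put
$$s_j=(\xi_k^2-4a_j^2)^{1/2},\qquad\Lambda_j=\frac{\xi_k+s_j}{2a_j},\qquad d_{j-1}=a_jp_j-\tfrac12(\xi_k-s_j)p_{j-1}.$$
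As $s_j$ decreases, induction in the recurrence gives $p_j\ge\Lambda_jp_{j-1}>0$. Hence $d_\ell\ge s_{\ell+1}p_\ell$. The recurrence also gives $d_\ell\le\Lambda_\ell d_{\ell-1}$ and $d_0\le\xi_k$. So for $\ell\le M$,
$$p_\ell\le\frac{\xi_k}{s_{\ell+1}}\prod_{j\le\ell}\Lambda_j,\qquad\frac{\xi_k}{s_{\ell+1}}\lesssim\langle\ell\rangle^{1/2}.$$

The derivative of $\operatorname{arccosh}(\xi/y)$ is $-y^{-1}(1-y^2/\xi^2)^{-1/2}$. It follows that $\sum_{j\le\ell}\log(\Lambda_j/\lambda_j)\le\frac14\log\langle\ell\rangle+O(1)$. For $\ell\ge M$ the recurrence gives $|p_{\ell+1}|\le2.05|p_\ell|+|p_{\ell-1}|$. Altogether,
$$|p_\ell|\lesssim\langle\ell\rangle^{3/4}(5/2)^{(\ell-M)_+}W_\ell\qquad\text{for all }\ell .$$
Now (2.3) and Lemma 4.2 give $\sum_{\ell>n}|\hat F_\ell(k)p_\ell|\lesssim kn^{-1/4}$. The limit (5.1) may therefore be taken term by term.

*Step 3: The limit.* For fixed $\ell$, (4.6) gives $\Phi_\ell=O(\nu^\ell)$. Products with $\ell_1+\ell_2+\ell_3>\ell$ contribute $O(\nu^{\ell+1})$ to $F_\ell$. The leading coefficient of $\Theta_\ell$, as a polynomial in $\cos\theta$, is $(4\pi)^{-1/2}\prod_{j\le\ell}c_j^{-1}$. By (4.1), induction on $\ell$ and the invertibility of $D$, the limits
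$$z_\ell=\lim_{\nu\to0}\frac{(\omega/\nu)^\ell\,\Phi_\ell}{\sqrt{4\pi}\,\prod_{j\le\ell}a_j(0)}$$
exist in $H^1$. We have $z_0=Q\sinh r$, and for $\ell\ge1$,
$$(L_\ell+\omega)z_\ell=\frac\omega\ell A_\ell z_{\ell-1}+f_\ell,\qquad f_\ell=\sum_{\ell_1+\ell_2+\ell_3=\ell}(-1)^{\ell_3}\frac{\ell_1!\,\ell_2!\,\ell_3!}{\ell!}\,\frac{z_{\ell_1}z_{\ell_2}z_{\ell_3}}{\sinh^2r}. \tag{5.2}$$
The same formula defines $f_0$. Also $p_\ell\sim\xi^\ell/\prod_{j\le\ell}a_j(0)$. Thus (5.1) holds with
$$S(\omega)=\sum_{\ell\ge0}\int_0^\infty f_\ell\,\phi_\ell^0\,dr,\qquad\phi_\ell^0=\lim_{k\to0}\phi_\ell/k. \tag{5.3}$$

The $z_\ell$ are holomorphic in $\omega$. For complex $\omega$, apply Lemma 4.2 to $\Phi^M$ and let $\nu\to0$. This gives $\sum\langle\ell\rangle^{-1/4}\|\sinh r\,f_\ell\|_2\lesssim1$. By (2.3), the series (5.3) converges uniformly near each $\omega_0>0$. Hence $S$ is analytic on $(0,\infty)$. ∎

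### 5.3. Nonvanishing of $S$

The following lemma completes the proof of Proposition 3.1.

**Lemma 5.1.** $S(\omega)>0$ for all small $\omega>0$.

*Proof.* Let $\omega\le1$. In this proof constants are independent of $\omega$. Put $b_\ell^2=((L_\ell+\omega)z_\ell,z_\ell)$, so that $|z_\ell|\le r^{1/2}b_\ell$. The variational characterization of $Q$ gives $b_0\lesssim1$, so $I=\int rf_0\,dr\lesssim1$.

The Green function of $-\partial_r^2+\omega$ gives $z_0\le I$. By the equation and Hardy's inequality,
$$\|z_0'\|_2^2\le\int z_0^4\sinh^{-2}r\,dr\le4I^2\|z_0'\|_2^2,$$
so $I\ge\frac12$. Moreover $|\hat z_0(k)|\lesssim k/(k^2+\omega)$, whence $\|z_0\|_2\lesssim\omega^{-1/4}$.

Since $L_-\ge0$ in degree zero and $L_+\ge0$ in degree one, $D\gtrsim\ell^2\sinh^{-2}r\gtrsim\ell^2Q^2$ in degree $\ell\ge1$. Therefore
$$L_\ell+\omega\le(1+C\ell^{-2})D.$$
In the norm dual to $b_\ell$, the term $\frac\omega\ell A_\ell z_{\ell-1}$ is at most $\sqrt\omega\|z_{\ell-1}\|_2\le b_{\ell-1}$. In particular $b_1\lesssim\omega^{1/4}$.

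For $\ell\ge1$,
$$\|rz_\ell/\sinh r\|_2^2\le\|z_\ell/\sinh r\|_2\,\|r^2z_\ell/\sinh r\|_2\lesssim\ell^{-1}b_\ell^2.$$
The factorial coefficients in (5.2) have bounded sum. Hence the terms of $f_\ell$ not involving $z_\ell$, multiplied by $\sinh r$, are $O(\ell^{-1/2}\beta^2)$ in $L^2$, provided $\beta=\max_{1\le j<\ell}b_j\le1$. Thus
$$b_\ell\le(1+C\ell^{-2})(b_{\ell-1}+C\ell^{-3/2}\beta^2)\qquad(\ell\ge2).$$
By induction, $b_\ell\lesssim\omega^{1/4}$ for all $\ell\ge1$ when $\omega$ is small. Then $\|\sinh r\,f_\ell\|_2\lesssim\ell^{-1/2}\omega^{1/4}$. By (2.3), $S=\sqrt{2/\pi}\,I+O(\omega^{1/4})$. ∎

## 6. Local decay around a moving solitary wave

Fix $\omega_0\in[\omega_*,\infty)\setminus\mathcal E$ and a $\delta$-trapped solution, with $\delta$ small. From now on $Q$, $\mathcal V$ and $\mathcal L$ refer to $\omega_0$.

### 6.1. Modulation

The functions $e^{i\gamma}g_*\Phi_{\omega,v}$ form an eight-dimensional manifold. The form $(iT,T')$ is nondegenerate on it, by Proposition 2.2(b) and because $(L_-^{-1}P_jQ,P_jQ)>0$. The implicit function theorem gives $C^1$ parameters with
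$$u=e^{i\gamma}g_*(\Phi_{\omega,v}+\eta),\qquad(\eta,iT)=0,\qquad\|\eta\|_{H^1}+|v|+|\omega-\omega_0|\lesssim\delta .$$
Put $x(t)=g(t)o$ and choose the frame $g(t)$ parallel along $x(t)$. Then $g^{-1}\dot g=X_w$ with $|w|=|\dot x|$.

Let $\mathcal V_\Phi\eta$ and $\mathcal N$ be the linear and higher order parts in $\eta$ of $|\Phi+\eta|^2(\Phi+\eta)$. Then
$$i\partial_t\eta=(L+\dot\gamma-P_w)\eta-\mathcal V_\Phi\eta-\mathcal N+\mathcal R+\mathcal M,\qquad\mathcal M=(\dot\gamma-\omega)\Phi-P_{w-v}\Phi-i\dot\Phi. \tag{6.1}$$
We use (6.1) weakly, or in Duhamel form with the propagator
$$U(t,s)=e^{-i(\gamma(t)-\gamma(s))}\,(g(t)^{-1}g(s))_*\,e^{-i(t-s)L}.$$
Write $y=\|\eta\|_Y$ and $\operatorname{mod}=|\dot\gamma-\omega|+|w-v|+|\dot\omega|+|\dot v|$.

**Lemma 6.1.** We have $\operatorname{mod}\lesssim y^2+\varrho^2$. For $B=1$ and $B=P_v$,
$$(\dot\Phi,B\Phi)=(iB\mathcal R,\eta)+O\big(y\|\Phi\eta\|_2+y^3+\varrho^2y\big). \tag{6.2}$$

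*Proof.* Let $\mathcal L_\Phi=L+\omega-P_v-\mathcal V_\Phi$. Differentiating the orthogonality conditions gives
$$(\mathcal M,T)=-(\eta,\mathcal L_\Phi T)+(\mathcal N,T)-(\mathcal R,T)+O(y\operatorname{mod}).$$
Differentiating the definition of $\mathcal R$ gives
$$\mathcal L_\Phi i\Phi=i\mathcal R,\qquad \mathcal L_\Phi X_j\Phi=X_j\mathcal R+[X_j,P_v]\Phi,$$
$$\mathcal L_\Phi\partial_\omega\Phi=\partial_\omega\mathcal R-\Phi,\qquad \mathcal L_\Phi\partial_{v_j}\Phi=\partial_{v_j}\mathcal R+P_j\Phi.$$
The field $[X_j,X_v]$ is a rotation. By covariance, $[X_j,P_v]\Phi$ is a real combination of the $i\partial_{v_k}\Phi$. So all terms not containing $\mathcal R$ are orthogonal to $\eta$. Also $|(\mathcal N,T)|\lesssim y\|\Phi\eta\|_2+y^3$. With Proposition 3.1(b) and nondegeneracy, this proves the first claim.

Now take $T=iB\Phi$, so that $\mathcal L_\Phi T=iB\mathcal R$. We have $(\mathcal R,T)=0$, because $\mathcal R$ is the gradient of a functional invariant under $e^{isB}$. Finally $(\mathcal M,T)=-(\dot\Phi,B\Phi)$. The other terms of $\mathcal M$ drop out by self-adjointness and by the symmetry of $\Phi$ about the axis $v$. ∎

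### 6.2. The decay estimate

For bounded $b\ge0$ on $[0,\infty)$, put
$$\mathcal Jb(t)=\int_0^\infty\langle t-s\rangle^{-3/2}\sup_{|s'-s|\le1}b(s')\,ds .$$
Then $b$, $\mathfrak d*b$ and $\mathcal J\mathcal Jb$ are all $O(\mathcal Jb)$.

**Proposition 6.2.** Let $\zeta:[0,\infty)\to Y$ be bounded and satisfy
$$\zeta(t)=f(t)+i\int_0^tU(t,s)(\mathcal V\zeta+E)(s)\,ds,$$
where $\|E\|_{Y^*}\lesssim\delta\|\zeta\|_Y+b$ and $\|f\|_Y+\max_T|(\zeta,iT)|\lesssim b$. Then $\|\zeta(t)\|_Y\lesssim\mathcal Jb(t)$.

*Proof. Step 1: The wave at rest.* Let $\mathcal K(\tau)=i1_{\tau>0}e^{-i\tau(L+\omega_0)}\mathcal V$. By the explicit kernel and the decay of $Q$, this is compact on $Y$ and norm continuous for $\tau>0$. Its norm is $O(\mathfrak d(\tau))$. Let $T_0$ range over the tangent vectors at $Q$. We claim that bounded $\zeta:\mathbb R\to Y$ satisfy
$$\sup\|\zeta\|_Y\lesssim\sup\|\zeta-\mathcal K*\zeta\|_Y+\max_{T_0}\sup|(\zeta,iT_0)|. \tag{6.3}$$

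If not, there are $\zeta_n$ with $\sup\|\zeta_n\|_Y=1$ and $\|\zeta_n(0)\|_Y\ge\frac12$ for which the right side tends to zero. The functions $\mathcal K*\zeta_n$ are equicontinuous and take values in a fixed compact set. A subsequence of $\zeta_n$ thus converges to a bounded $\zeta\ne0$ with $\zeta=\mathcal K*\zeta$ and $(\zeta,iT_0)=0$.

The pair $Q(\zeta,\bar\zeta)$ solves a homogeneous convolution equation with symbol $\mathcal B(\lambda)$. By Proposition 2.2(a) and the operator-valued Wiener lemma [BoP], near each $\lambda\ne0$ the inverse $\mathcal B^{-1}$ agrees with the Fourier transform of an integrable kernel. So the time spectrum of $\zeta$ is contained in $\{0\}$, and $\zeta$ is constant. Then $\mathcal L\zeta=0$, and orthogonality forces $\zeta=0$. This proves (6.3).

*Step 2: Weights and motion.* Let $j_\Lambda(t)=\langle t/\Lambda\rangle^{-3/2}$. Splitting the integral at $|\tau|=\frac12\max(\Lambda,|t|)$ gives
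$$\int\mathfrak d(\tau)\,|j_\Lambda(t-\tau)-j_\Lambda(t)|\,d\tau\lesssim\Lambda^{-1/2}j_\Lambda(t).$$
The same inequality holds for the weight
$$\mathsf w(t)=\mu+\int_0^\infty j_\Lambda(t-s)\sup_{|s'-s|\le1}b(s')\,ds,\qquad\mu>0.$$

Next, $|\dot\gamma-\omega_0|+|w|\lesssim\delta$. By compactness of $\mathcal K(\tau)$ and strong continuity of $g_*$,
$$\|iU(t,t-\tau)\mathcal V-\mathcal K(\tau)\|_{Y\to Y}\le\kappa_\delta(\tau)\lesssim\mathfrak d(\tau),\qquad\|\kappa_\delta\|_{L^1}\to0\quad(\delta\to0).$$
Also $\|T-T_0\|_{Y^*}\lesssim\delta$. Extend $\zeta$ by zero and apply (6.3) to $\zeta/\mathsf w$:
$$\sup\|\zeta/\mathsf w\|_Y\lesssim1+(\Lambda^{-1/2}+\|\kappa_\delta\|_{L^1}+\delta)\sup\|\zeta/\mathsf w\|_Y.$$
Fix $\Lambda$ large and $\delta$ small, absorb the last term, and let $\mu\to0$. ∎

Put $\mathsf a=\|\eta(0)\|_\Sigma$. Applying Proposition 6.2 to (6.1) gives
$$y(t)\lesssim\mathsf a\langle t\rangle^{-3/2}+\mathcal J\varrho(t). \tag{6.4}$$

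## 7. The friction law and proof of Theorems 1.2 and 1.3

### 7.1. The effective equation

Write $\nu=|v|$. Call a time $t$ *good* if $\epsilon=\varrho(t)>0$ satisfies
$$t\ge\max(\epsilon^{-1},\mathsf a^4),\qquad\varrho(s)\le\epsilon^{0.99}(1+t/\langle s\rangle)^{1/2}\quad\text{for all }s\ge0.$$

**Proposition 7.1.** At every good time,
$$-\nu\dot\nu\simeq\Gamma',\qquad|\dot\omega|\lesssim\Gamma',\qquad\xi^{-2}e^{-\pi\xi}\lesssim\dot\xi\lesssim\xi^{2C_0+3}e^{-\pi\xi}.$$

*Proof. Step 1: Distant times.* By (6.4),
$$y(s)+\mathcal J\varrho(s)\lesssim b(s):=\mathsf a\langle s\rangle^{-3/2}+\epsilon^{0.99}(1+t/\langle s\rangle)^{1/2}.$$
Let $t_*=\epsilon^{-1/2}$ and $I=[t-3t_*,t+3t_*]$. On $I$ we have $b\lesssim\epsilon^{0.99}$. For $t'\in I$,
$$\int_{|s-t'|\ge t_*}\langle t'-s\rangle^{-3/2}b(s)\,ds\lesssim\mathsf at^{-3/2}+\epsilon^{0.99}t_*^{-1/2}\lesssim\epsilon^{1.2}. \tag{7.1}$$

*Step 2: Freezing the parameters.* On $I$, Lemma 6.1 gives $\operatorname{mod}\lesssim\epsilon^{1.98}$. So $\omega$ and $\dot\gamma$ differ from $\omega(t)$, and $v$ and $w$ differ from $v(t)$, by $O(\epsilon^{1.48})$.

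We claim that on $I$,
$$g(s)=g_0\exp(sX_{v(t)})\exp\mathfrak h(s),\qquad|\mathfrak h(s)|\lesssim\epsilon^{0.9},$$
for some isometry $g_0$. Indeed, this ansatz turns $g^{-1}\dot g=X_w$ into $\dot{\mathfrak h}=-[X_{v(t)},\mathfrak h]+O(\epsilon^{1.48})$. The error is Lipschitz in $\mathfrak h$ with the same bound. The map $\operatorname{ad}X_{v(t)}$ is symmetric for a fixed inner product on the Lie algebra. Integrate each eigencomponent from the end of $I$ from which it does not grow. This defines a contraction and proves the claim.

Let $\widetilde Z(t')=-i\int_0^{t'}U(t',s)\mathcal R(s)\,ds$, and let $Z$ be the field of Proposition 3.1 for the parameters at time $t$. By the claim, Proposition 3.1(b), Lemma 2.1 and (7.1),
$$\widetilde Z(t')=(\exp(-\mathfrak h(t')))_*Z+O_Y(\epsilon^{1.2})\qquad(|t'-t|\le2t_*). \tag{7.2}$$
For these times $\|\widetilde Z\|_Y\lesssim\epsilon$. Use Proposition 3.1(c) inside the ball $r\le\frac12\log\xi$, and Proposition 3.1(a) outside it. This gives
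$$\|\Phi\widetilde Z\|_2+|(\widetilde Z,iT)|\lesssim\nu^K\epsilon .$$

*Step 3: The remainder.* Apply Proposition 6.2 to $\zeta=\eta-\widetilde Z$. Its source $\mathcal V_\Phi\widetilde Z+\mathcal N-\mathcal M$, its free part and its orthogonality errors are $O(\nu^K\epsilon)$ for $|s-t|\le2t_*$. Elsewhere they are $O(b)$. By (7.1), $\|\zeta(t)\|_Y\lesssim\nu^K\epsilon$. So at time $t$,
$$y\lesssim\epsilon,\qquad\|\Phi\eta\|_2\lesssim\nu^K\epsilon. \tag{7.3}$$

*Step 4: Conclusion.* Define $\mathsf n(\omega,\nu)=\frac12\|\Phi\|_2^2$ and $\mathsf p(\omega,\nu)=\frac12(\Phi,P_{v/\nu}\Phi)$. By (6.2), (7.2) and (7.3),
$$\dot{\mathsf n}=-\Gamma+O(\nu^K\epsilon^2),\qquad\nu\dot{\mathsf p}=-\Gamma'+O(\nu^K\epsilon^2).$$
By Proposition 3.1(d) and the choice of $K$, the errors are $O(\nu\Gamma)$.

Now $|\partial_\omega\mathsf n|\simeq1$ and $\partial_\nu\mathsf p\simeq1$, while $\partial_\nu\mathsf n$ and $\partial_\omega\mathsf p$ are $O(\nu)$. Since $\Gamma\lesssim\Gamma'$, the first two assertions follow. They give $\dot\xi\simeq\xi^3\Gamma'$. Finally $\xi^{-5}e^{-\pi\xi}\lesssim\Gamma'\lesssim\varrho^2$. ∎

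### 7.2. Proof of Theorem 1.2

Constants may now depend on an upper bound for $\mathsf a$.

*Step 1: The wave slows down.* We show that for every $0<\alpha<\frac12$,
$$\varrho(t)\lesssim_\alpha\langle t\rangle^{-\alpha}. \tag{7.4}$$
For $\tau\ge1$ let $G(t)=\min(\langle t\rangle,\tau)^\alpha\varrho(t)$ and $G_*=\sup G<\infty$. Suppose $G_*$ is large and $G(t)\ge G_*/2$. Then
$$\varrho(t)\ge\tfrac12G_*\langle t\rangle^{-\alpha},\qquad\varrho(s)\le2\varrho(t)(1+t/\langle s\rangle)^\alpha\quad\text{for all }s.$$
So $t$ is large and good. By Proposition 7.1, the one-sided derivatives at $t$ satisfy
$$\frac d{dt}\log G\le\frac\alpha t-c\varrho^{1/\alpha}\le\frac\alpha t-\frac{c\,(G_*/2)^{1/\alpha}}{\langle t\rangle}<0 .$$
This is impossible at the first time at which $G\ge G_*/2$. Hence $G_*$ is bounded independently of $\tau$, which proves (7.4).

*Step 2: The dichotomy.* Let $\beta=1/\xi=\nu/\omega$, and regard $\varrho$ also as a function of $\beta$. By (6.4) and (7.4), $|\dot\beta|\lesssim\operatorname{mod}\lesssim t^{-0.98}$.

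If $|\beta_1-\beta_2|\lesssim t^{-0.08}$, then $\varrho(\beta_1)\lesssim\varrho(\beta_2)+t^{-10}$. To see this, treat $\beta_2\ge(\log t)^{-2}$ and $\beta_2<(\log t)^{-2}$ separately. Use this observation in (6.4) for $|s-t|\le t^{0.9}$, and (7.4) elsewhere. We obtain
$$y\lesssim\varrho+t^{-0.9},\qquad|\dot\beta|\lesssim\varrho^2+t^{-1.8}.$$

Set $\tilde\beta=\beta-t^{-3/4}$. By the same observation, there is $t_{\mathsf a}$ such that $\frac d{dt}\tilde\beta\ge-C\varrho(\tilde\beta)^2$ whenever $t\ge t_{\mathsf a}$ and $\tilde\beta>0$. For every $0<c<\pi$ this implies $\frac d{dt}e^{c/\tilde\beta}\le C_c$. Suppose that
$$\beta(t_0)>t_0^{-3/4}\quad\text{for some }t_0\ge t_{\mathsf a}. \tag{7.5}$$
Then $\tilde\beta$ stays positive and $\pi\xi\le(1+o(1))\log t$. Together with (7.4), this gives $\varrho=t^{-1/2+o(1)}$.

If (7.5) fails, then $\varrho$ decays faster than any power of $t$. So $y\lesssim t^{-3/2}$ and $\operatorname{mod}\lesssim t^{-3}$. Since $v\to0$, we get $|v|+|w|\lesssim t^{-2}$, and $\omega$ converges. This is the rest case.

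*Step 3: The drift law.* Assume (7.5). By (7.4) with $\alpha=0.499$ and $\varrho=t^{-1/2+o(1)}$, all large times are good. Proposition 7.1 gives
$$(\log t)^{-C}\lesssim\frac d{dt}e^{\pi\xi}\lesssim(\log t)^C,\qquad|\dot\omega|\lesssim-\nu\dot\nu,\qquad\int^\infty\Gamma\,dt<\infty.$$
Thus $\pi\xi=\log t+O(\log\log t)$ and $\omega=\omega_++O(\nu^2)$. Since $|\dot x|=\omega/\xi+O(t^{-0.98})$, the formula for the speed follows.

For the distance, let $\mathbf e(t)$ be the image of $v/\nu$ under $g(t)$. Then $\dot x=\nu\mathbf e+o(\nu)$ and $\nabla_t\mathbf e=o(\nu)$. Fix a large $t_1$, put $\mathsf c=\cosh d(\cdot,x(t_1))$, and let $q=\langle\nabla\log\mathsf c,\mathbf e\rangle$ along $x(t)$. The Hessian of $\mathsf c$ is $\mathsf c$ times the metric, so
$$\dot q=\nu(1-q^2+o(1)),\qquad\frac d{dt}\log\mathsf c=\nu(q+o(1)).$$
As $q(t_1)=0$ and $\int\nu\,dt=\infty$, we have $q\to1$. Therefore $d(x(t),o)\sim\int^t\nu\sim\pi\omega_+t/\log t$.

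*Step 4: Scattering.* It suffices to show that $U(0,t)\eta(t)$ converges in $L^2$. By Lemma 2.1 and the $TT^*$ argument, any source in $L^2_tY^*$ has a convergent Duhamel integral. This settles the rest case.

In the drift case, (7.3) shows that $\mathcal V_\Phi\eta+\mathcal N-\mathcal M$ is $O(\nu^K\varrho)=O(\Gamma^{1/2})$ in $Y^*$, which is square integrable. For the source $\mathcal R$, let $I(t)=\int_{t_1}^tU(t,s)\mathcal R(s)\,ds$. By (7.2),
$$\frac d{dt}\|I\|_2^2=2(\mathcal R,I)\lesssim\Gamma(t)+\varrho(t)\int_0^{t_1}\mathfrak d(t-s)\varrho(s)\,ds .$$
By Step 3 and (7.4), the integral of the right side over $[t_1,\infty)$ tends to zero as $t_1\to\infty$. This proves convergence. The limit lies in $H^1$ because $\eta$ is bounded there. ∎

### 7.3. Proof of Theorem 1.3

*Step 1: Coercivity.* While the solution is near the ground states, put $V=\Phi+\eta-Q$ and $d=\|V\|_{H^1}$. By the orthogonality conditions, $d\simeq\|\eta\|_{H^1}+|v|+|\omega-\omega_0|$.

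We have $(\psi_+,i\psi_-)=2e_0^{-1}(L_-\operatorname{Im}\psi_+,\operatorname{Im}\psi_+)>0$. Define $a_\pm=(V,i\psi_\mp)/(\psi_\pm,i\psi_\mp)$. The vectors $i\psi_\pm$ are orthogonal to $\ker\mathcal L$, and $|\dot\gamma-\omega_0|+|w|\lesssim d$. Hence
$$\dot a_\pm=\pm e_0a_\pm+O(d^2). \tag{7.6}$$

The form $\mathcal L$ has one negative direction, and it has signature $(1,1)$ on the span of $\psi_\pm$. So it is coercive on $\{a_\pm=0\}$ modulo its kernel. The kernel is controlled by $(V,iT_0)$ for $T_0=\partial_\omega Q$ and $T_0=L_-^{-1}P_jQ$. These pairings are $O(d^2)$, because those four vectors are mutually orthogonal for the form $(i\,\cdot,\cdot)$.

For $h=O(\varepsilon)$, conservation of $\frac12((L+\omega_0)u,u)-\frac14\|u\|_4^4$ gives $(\mathcal LV,V)=O(\varepsilon^2+d^3)$. Therefore
$$d^2\lesssim\varepsilon^2+a_+^2+a_-^2. \tag{7.7}$$

*Step 2: Choice of $h$.* Since $a_+(0)=h+O(\varepsilon+h^2)$, there is an interval of values $h=O(\varepsilon)$ on which $a_+(0)$ runs from $-\varepsilon$ to $\varepsilon$ and stays in between. As long as $|a_+|\le\varepsilon$, (7.6), (7.7) and continuity give $|a_-|+d\lesssim\varepsilon$.

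By (7.6), $a_+$ crosses $\pm\varepsilon$ transversally outward. The sets of $h$ that exit on the two sides are thus open, disjoint and nonempty. By connectedness some $h$ never exits. Its solution is global and $O(\varepsilon)$-trapped.

*Step 3: Drift.* Pair the data with $P_jQ$. Since $\psi_+$ is radial, the hypothesis on $f$ gives $|v(0)|\simeq\varepsilon$. Also $\mathsf a\lesssim\varepsilon$ and $\sup_t\varrho\le e^{-c/\varepsilon}$.

By (6.4) and Lemma 6.1, $|v(t)-v(0)|\lesssim\varepsilon^2$ for $t\le t_0=\varepsilon^{-2}$. Thus $\beta(t_0)\gtrsim\varepsilon\gg t_0^{-3/4}$. The time $t_{\mathsf a}$ is bounded for $\mathsf a\le1$, so (7.5) holds for small $\varepsilon$. ∎
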